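\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Finite-time breakdown of water waves]{A virial technique for breaking waves: the case of gravity waves over a flat bed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Singular solutions of the water-wave equations have been constructed by starting close to the singular configuration. We prove instead a breakdown criterion in terms of conserved quantities. A periodic irrotational gravity wave over a flat bed, in two or three dimensions, cannot remain a classical solution for all time if its volume $M$, momentum $P$ and energy $E$ satisfy $3|P|^2>4ME$. The surface is allowed to overturn, and no bound on its geometry is assumed. A local version holds for finite-energy disturbances of still water. Both apply to smooth graphs of arbitrarily small slope, and bound the lifespan by a multiple of the crossing time. The main step is a substitute for the Poincar\'e inequality, valid for every shape of the fluid and obtained in a freely falling frame. For the Whitham equation we show that all data whose ratio of Hamiltonian to momentum lies outside $[-4,5]$ have finite lifespan. The method does not determine the type of the singularity.
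\end{abstract}

\maketitle

\section{Introduction}
This paper shows that a water wave can be forced to break down by its conserved quantities alone. Shallow-water theory has predicted since the nineteenth century that long waves steepen, but it loses its validity before the slope of the surface is of order one. For the full equations, local well-posedness is due to Wu \cite{Wu97,Wu99} in deep water and to Lannes \cite{La} in finite depth; periodic data are covered by Alazard--Burq--Zuily \cite{ABZ}. Small waves exist globally in several settings, see Wu \cite{Wu11}, Germain--Masmoudi--Shatah \cite{GMS}, Ionescu--Pusateri \cite{IP}, Alazard--Delort \cite{AD}, Wang \cite{Wa} and, recently, Ifrim--Pineau--Tataru \cite{IPT}. In the opposite direction, Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez proved that a graph may overturn \cite{CCFGL}. Splash singularities, where the surface touches itself, were found by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG}, and in three dimensions by Coutand--Shkoller \cite{CS}. These solutions are obtained from a short-time analysis around the critical configuration. The problem of following a wave all the way from a graph to a splash is discussed in \cite{CCFGG2}. To our knowledge, there has been no criterion for breakdown in terms of conserved quantities, nor any proof that a gently sloping wave can become singular.

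Our starting point is the model that Whitham \cite{Wh} proposed for peaking and breaking,
\begin{equation}\label{eq:whitham}
\eta_t+(K*\eta+\eta^2)_x=0,\qquad \hat K(\xi)=\Big(\frac{\tanh\xi}{\xi}\Big)^{1/2}.
\end{equation}
It has highest periodic and solitary waves, by Ehrnstr\"om--Wahl\'en \cite{EW} and Truong--Wahl\'en--Wheeler \cite{TWW}. Breaking was proved by Hur \cite{Hur} and Saut--Wang \cite{SW} under conditions on the initial slope; see also \cite{CYY,Lee}. Arnesen, Ehrnstr\"om and Stefanov \cite{AES} constructed solitary waves of \eqref{eq:whitham} by maximisation. They observed that the natural problem has no finite supremum, and repaired it by modifying the nonlinearity above the level of the highest wave. It is natural to ask what becomes of the states that such a cut-off excludes. We show that the Hamiltonian, which is unbounded at fixed momentum, is bounded on the data that give global solutions. A sufficiently extreme combination of conserved quantities thus rules out every smooth motion, steady or not.

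Our main result is that the same is true of the water-wave problem itself. Let the fluid occupy a region $\Omega(t)$ between the bed $z=0$ and a free surface $\Gamma(t)$, and let it have velocity $u=\nabla\phi$, with vertical component $w$. The equations are
\begin{equation}\label{eq:euler}
\begin{aligned}
\Delta\phi=0,\qquad \phi_t+\tfrac12|u|^2+gz+p&=0 &&\text{in }\Omega(t),\\
w&=0&&\text{on } z=0,\\
p&=0&&\text{on }\Gamma(t),
\end{aligned}
\end{equation}
where $g>0$ and $\Gamma(t)$ moves with the fluid. When $\Omega(t)$ and $\phi$ are horizontally periodic, the volume, momentum and energy of one period,
\[
M=\int_{\Omega(t)}1,\qquad P=\int_{\Omega(t)}\nabla_x\phi,\qquad E=\int_{\Omega(t)}\big(\tfrac12|u|^2+gz\big),
\]
are conserved. \emph{We prove that the solution has finite lifespan whenever}
\begin{equation}\label{eq:criterion}
3|P|^2>4ME,
\end{equation}
that is, whenever the motion of the centre of mass carries more than two thirds of the energy.

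The idea is the following. The kinetic energy $E_k$ is at least $|P|^2/2M$, and
\begin{equation}\label{eq:virial}
\ddt\int_{\Omega(t)}(\phi+zw)=\int_{\Omega(t)}\big(\tfrac12|u|^2+w^2-2gz\big)\ge 3E_k-2E .
\end{equation}
Identities of this kind are due to Benjamin--Olver \cite{BO} and Longuet-Higgins \cite{LH}, and were used by Alazard--Zuily \cite{AZ} to study equipartition of energy. Under \eqref{eq:criterion} the integral on the left grows linearly, and one would like to reach a contradiction as in Glassey \cite{Gl} or Sideris \cite{Si}. The obstacle is that the energy does not control $\phi$: the fluid may form thin films, jets and filaments, so there is no uniform Poincar\'e inequality. We use gravity in its place. The pressure is non-negative, so the potential cannot increase on the bed. \emph{The part of the fluid where the potential is much larger than on the bed is then essentially in free fall, and since it cannot fall for long, it must have small volume.} A falling body also drives Coutand's singularity results for two-phase and fluid--body problems \cite{Cou}. Here the body is a level set of the potential, and we follow it by composing with cut-off functions, in the spirit of DiPerna--Lions \cite{DL}.

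The method requires no symmetry, no bound on derivatives and no restriction to graphs, and it is the same in two and three dimensions. It does not tell whether the solution ends in a self-intersection or in a loss of regularity, and we make no claim that the constant in \eqref{eq:criterion} is optimal.

Section~\ref{sec:prelim} fixes the class of solutions and records the sign of the pressure. Section~\ref{sec:model} treats the Whitham equation, and is independent of the rest.

Section~\ref{sec:virial} is the core of the paper. Proposition~\ref{prop:fall} is the free-fall estimate, and Proposition~\ref{prop:virial} is a version of \eqref{eq:virial} in which every error is controlled by the energy.

The main result, Theorem~\ref{thm:main}, is found in Section~\ref{sec:main}. It covers both periodic waves and localised disturbances of still water, and includes a bound on the lifespan. Two families of examples follow. In the first, any periodic profile whose harmonic mean depth is less than a third of its mean depth is given a sufficiently large speed. In the second, a hump of height $a$ moves faster than $\sqrt{2ga}$ over a sufficiently thin layer. Either may be stretched horizontally by an arbitrary factor $L\geq 1$, and then breaks down within a time $O(L)$.

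\section{Preliminaries}\label{sec:prelim}
We write $\lesssim$ and $O(\cdot)$ for estimates with absolute constants. Points are denoted by $(x,z)\in D\times\R$, where $D$ is $\R^d$ or a flat $d$-dimensional torus and $d\in\{1,2\}$. The vertical unit vector is $e_z$, and $D_t=\partial_t+u\cdot\nabla$. Outside Section~\ref{sec:model}, integrals with no domain or measure indicated are volume integrals over $\Omega(t)$.

\subsection{Classical solutions}
A \emph{classical solution} on $[0,T]$ consists of open sets $\Omega(t)\subset D\times(0,\infty)$ and a single-valued potential $\phi$ that solve \eqref{eq:euler}. The boundary of $\Omega(t)$ is the union of the bed $D\times\{0\}$ and an embedded hypersurface $\Gamma(t)\subset\{z>0\}$, which has the fluid on one side and normal velocity $\partial_n\phi$. Both $\Gamma$ and $\phi$ are $C^2$ in space and time, the latter up to the boundary. We consider two cases.
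\begin{itemize}
\item[(P)] \emph{Periodic solutions.} Here $D$ is a torus and $\Omega(t)$ is bounded, uniformly on $[0,T]$. We put $h=0$.
\item[(L)] \emph{Localised solutions.} Here $D=\R^d$. Outside a fixed bounded set, $\Omega(t)$ is the region below a graph $z=H(x,t)$, and for some $h>0$ one has $H\to h$, $u\to0$ and $\phi_t\to-gh$ uniformly as $|x|\to\infty$. The initial potential is bounded, and the energy \eqref{eq:energy} is finite and conserved.
\end{itemize}
The conditions in (L) hold for the usual solutions in Sobolev spaces of high order; the limit of $\phi_t$ only reflects that $z$ is measured from the bed. With $\Omega_h=D\times(0,h)$, the energy is in both cases
\begin{equation}\label{eq:energy}
E=E_k+E_p,\qquad E_k=\frac12\int|u|^2,\qquad E_p=g\int_{\Omega(t)\triangle\Omega_h}|z-h| .
\end{equation}
We write $\phi_0$ for the initial potential and $\omega=\sup\phi_0-\inf\phi_0$ for its oscillation. The \emph{lifespan} $T_*$ is the supremum of all $T$ for which there is a classical solution on $[0,T]$ with the given data.

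\subsection{Transport identities}
From \eqref{eq:euler} one has
\begin{equation}\label{eq:material}
D_t\phi=\tfrac12|u|^2-p-gz,\qquad D_tu=-\nabla p-ge_z .
\end{equation}
The flow is incompressible and carries the boundary with it. For a $C^1$ function $f$, and a $C^1$ vector field $\xi$ tangent to the bed, we therefore have
\begin{equation}\label{eq:transport}
\ddt\int f=\int D_tf,\qquad \ddt\int\xi\cdot u=\int\big(u\cdot D_t\xi+p\dive\xi-g\,\xi\cdot e_z\big).
\end{equation}
In case (P), these identities and \eqref{eq:material} give the conservation of volume, momentum and energy. In case (L), the functions $u$, $p$ and $\phi_t$ are bounded, so \eqref{eq:transport} holds whenever $f$, $\xi$ and their first derivatives decay exponentially in $x$.

\subsection{The pressure and the potential on the bed}
The first assertion below is the maximum principle behind the Taylor sign condition in \cite{Wu97,La}.

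\begin{lemma}\label{lem:pressure}
Every classical solution satisfies $p\ge0$ in $\Omega(t)$, and $\phi\le\sup\phi_0$ on the bed. In case (L), also $\limsup_{|x|\to\infty}\phi\le\sup\phi_0$, uniformly on $[0,T]$.
\end{lemma}

\begin{proof}
We have $\Delta p=-|\nabla^2\phi|^2\le0$ in the fluid, and $p_z=-g<0$ on the bed. In case (L), $p-g(h-z)\to0$ at infinity, so $\liminf_{|x|\to\infty}p\ge0$. A negative infimum of $p$ would thus be attained. It cannot be attained on the bed or on $\Gamma(t)$. At an interior point it would make $p$ constant on a component of $\Omega(t)$, which is impossible because the boundary of every component meets $\Gamma(t)$. Hence $p\ge0$.

On the bed, $\phi_t=-\frac12|u|^2-p\le0$. The last assertion follows by integrating $w=\phi_z$ upwards from the bed, since $w\to0$ and $H\to h$.
\end{proof}

We also note that, for every integrable function $\rho(x)$ with $0\le\rho\le1$,
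\begin{equation}\label{eq:potential}
g\int\rho z\le E_p+gh\int\rho .
\end{equation}
Indeed, $\int\rho\,(z-h)$ is the sum of $\int_{\Omega(t)\triangle\Omega_h}\rho\,|z-h|$ and the non-positive number $\int_{\Omega_h}\rho\,(z-h)$.

\section{The model problem}\label{sec:model}
Solutions $\eta\in C([0,T];H^s(\R))$ of \eqref{eq:whitham}, $s>\frac32$, conserve the momentum and the Hamiltonian,
\[
\cP=\frac12\int_\R\eta^2\dd x,\qquad \cH=\int_\R\Big(\frac12\eta\,K*\eta+\frac13\eta^3\Big)\dd x .
\]
By \cite[Lemma 2.1]{AES}, the kernel $K$ is even, positive and decreasing on $(0,\infty)$, and has unit integral. The layer cake formula then gives
\begin{equation}\label{eq:boxes}
K=\int_0^\infty\frac{\mathbf 1_{(-r,r)}}{2r}\dd\nu(r)
\end{equation}
for a probability measure $\nu$. The proof below uses an interaction functional of the kind known from scalar conservation laws, see Golse--Perthame \cite{GP}.

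\begin{proposition}\label{prop:whitham}
Let $0\neq\eta\in C([0,T];H^s(\R))$, $s>\frac32$, solve \eqref{eq:whitham}. If $\cH/\cP$ lies at distance $\gamma>0$ from the interval $[-4,5]$, then $T\le4\cP/\gamma^2$.
\end{proposition}

\begin{proof}
Put $N=\|\eta\|_{L^2}$ and $y(t)=\|\eta\|_{L^4}^2$. Since $0\le\frac12\int\eta\,K*\eta\le\cP$, we have $\frac13|\int\eta^3|\ge(4+\gamma)\cP$. As $\int|\eta|^3\le yN$, it follows that
\begin{equation}\label{eq:y}
y(t)\ge\big(6+\tfrac32\gamma\big)N,\qquad 0\le t\le T.
\end{equation}
For $\ell>0$, let $\kappa=\frac1{2\ell}e^{-|x|/\ell}$ and $q=\frac12\operatorname{sgn}(x)e^{-|x|/\ell}$, and define
\[
\Phi=q*\eta,\qquad f=\Phi_x=\eta-\kappa*\eta,\qquad Q=\int\Phi\,\eta^2 .
\]
Then $\|f\|_{L^2}\le N$, $\|\kappa*\eta\|_{L^\infty}\le N/(2\sqrt\ell)$ and $|Q|\le\frac12\sqrt\ell\,N^3$. By \eqref{eq:boxes} and a translation,
\[
-2\int\Phi\,\eta\,K*\eta_x=\int_0^\infty\!\!\int_\R\frac{\Phi(x+r)-\Phi(x)}{r}\,\eta(x)\eta(x+r)\dd x\dd\nu(r)=:I .
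\]
The difference quotient is an average of translates of $f$, so $|I|\le Ny$. Using $\Phi_t=\kappa*\eta^2-\eta^2-K*f$, we find
\begin{align*}
Q'&=\frac13\int\eta^4+\int\eta^2\,\kappa*\eta^2-\frac43\int\eta^3\,\kappa*\eta-\int\eta^2\,K*f+I\\
&\ge\frac y3\Big(y-6N-\frac{2N^2}{\sqrt\ell}\Big).
\end{align*}
Choose $\sqrt\ell=4N/\gamma$. Then $Q'\ge2\gamma N^2$ by \eqref{eq:y}, while $|Q|\le2N^4/\gamma$. Hence $T\le2N^2/\gamma^2$.
\end{proof}

\begin{remark}
The proposition applies whenever $|\int\eta^3|>\frac{15}2\int\eta^2$ initially, a condition that is unaffected by horizontal stretching. For comparison, the solitary waves of \cite{AES} have speeds $\mu\in(1,2)$ and satisfy $0<\cH/\cP<\mu$.
\end{remark}

\section{The virial estimate}\label{sec:virial}
We return to \eqref{eq:euler} and treat both cases at once. In case (L) we fix $R>0$ and let $\rho(x)=\sech(|x|/R)$. In case (P) we put $R=\infty$ and $\rho=1$. Then $0<\rho\le1$ and $|\nabla\rho|\le\rho/R$. Define
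\begin{equation}\label{eq:data}
M=\int_{\Omega(0)}\rho,\qquad P=\int_{\Omega(0)}\rho\,\nabla_x\phi_0,\qquad \cE=E+ghM,\qquad U^2=\frac{\cE}{M}.
\end{equation}
In case (P), the first three are the conserved quantities of the introduction.

We measure lengths in units of $U^2/g$ and times in units of $U/g$, and add a constant to $\phi$, so that $g=U=1$ and $\sup\phi_0=0$. Throughout this section we assume that
\begin{equation}\label{eq:standing}
0<\eps\le\tfrac1{10},\qquad T=\eps^{-12}(1+\omega),\qquad R\ge\eps^{-3}T,
\end{equation}
and that a classical solution exists on $[0,T]$. In particular,
\begin{equation}\label{eq:normal}
E_k+E_p+hM=M,\qquad h\le1,\qquad \int|u|^2\le2M,\qquad -\eps T\le\phi_0\le0 .
\end{equation}
Time averages over $[0,T]$ are denoted by $\langle\cdot\rangle$.

\subsection{A freely falling frame}
The following estimate takes the place of the Poincar\'e inequality.

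\begin{proposition}\label{prop:fall}
For $\eps T\le t\le T$, the set $\{\phi\ge\eps T\}\subset\Omega(t)$ has volume at most $26\eps M$.
\end{proposition}

\begin{proof}
Put $\Lambda=\eps T/3$ and $\tau=\eps^{-2}$. Then $\Lambda\ge\eps^{-10}$, $\tau\le\eps T$ and $2\tau+\tau^3/6<\Lambda/2$.

We begin with a rough bound. For small $\lambda>0$, let $F$ be a $C^1$ function that vanishes on $(-\infty,\lambda]$ and satisfies $0\le F'\le1$ and $F(a)\ge a-2\lambda$. By Lemma~\ref{lem:pressure}, $F(\phi)$ has bounded support and
\[
\ddt\int F(\phi)=\int F'(\phi)\big(\tfrac12|u|^2-p-z\big)\le M .
\]
The integral vanishes initially. Letting $\lambda\to0$, we obtain
\begin{equation}\label{eq:rough}
|\{\phi>\Lambda/2\}|\le\frac{2TM}{\Lambda}=\frac{6M}\eps,\qquad 0\le t\le T .
\end{equation}

Now fix $t_1\in[\eps T,T]$ and put $t_0=t_1-\tau$. For $t\in[t_0,t_1]$, write $s=t-t_0$ and
\[
\sigma=\phi+sz+\tfrac16s^3,\qquad v=\nabla\sigma=u+se_z .
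\]
These are the potential and the velocity seen from a frame released from rest at time $t_0$. By \eqref{eq:material},
\begin{equation}\label{eq:falling}
D_t\sigma=\tfrac12|v|^2-p,\qquad D_tv=-\nabla p,\qquad \dive v=0 .
\end{equation}
Let $\Sigma=\Sigma(t)$ be the subset of $\Omega(t)$ where $\sigma>\Lambda$. We have $\sigma<\Lambda$ wherever $\phi\le\Lambda/2$ and $z\le2$. By Lemma~\ref{lem:pressure}, this includes the bed and, in case (L), all points with $|x|$ large. The part of the fluid with $z>2$ has volume at most $E_p\le M$, so \eqref{eq:rough} gives $|\Sigma|\le7M/\eps$. Consequently,
\begin{equation}\label{eq:onSigma}
\int_\Sigma|w|\le\frac{4M}{\eps},\qquad \int_\Sigma|v|^2\le4M+\frac{14\tau^2M}{\eps}\le N,\qquad\text{where } N=18\eps^{-5}M .
\end{equation}

Choose $G\in C^1(\R)$ with $G=0$ on $(-\infty,\Lambda]$, $G=1$ on $[3\Lambda,\infty)$ and $0\le G'\le1/\Lambda$. Below, $G$ and $G'$ are evaluated at $\sigma$. Since $G$ has bounded support and vanishes on the bed, and $p$ vanishes on $\Gamma(t)$, integration by parts gives
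\[
-\int G\,\nabla p=\int G'p\,v,\qquad -\int G\,v\cdot\nabla p=\int G'p\,|v|^2 .
\]
Combining this with \eqref{eq:falling}, we obtain
\begin{align}
\ddt\int G\,v&=\frac12\int G'|v|^2\,v,\label{eq:fallmom}\\
\ddt\int\frac12G\,|v|^2&=\int G'\Big(\frac14|v|^4+\frac12p\,|v|^2\Big).\label{eq:fallen}
\end{align}
The pressure has cancelled in \eqref{eq:fallmom}, and has a favourable sign in \eqref{eq:fallen}. From \eqref{eq:fallen} and \eqref{eq:onSigma},
\[
\int_{t_0}^{t_1}\!\!\int G'|v|^4\dd t\le2N,\qquad\text{while}\qquad \int_{t_0}^{t_1}\!\!\int G'|v|^2\dd t\le\frac{\tau N}{\Lambda}.
\]
By the Cauchy--Schwarz inequality,
\[
\frac12\int_{t_0}^{t_1}\!\!\int G'|v|^3\dd t\le N\sqrt{\frac{\tau}{2\Lambda}}\le\frac{18M}{\eps}.
\]
The vertical component of $v$ is $w$ at time $t_0$, and $w+\tau$ at time $t_1$. Integrating the vertical component of \eqref{eq:fallmom} therefore yields
\[
\tau\int_{\Omega(t_1)}G\le\int_{\Sigma(t_0)}|w|+\int_{\Sigma(t_1)}|w|+\frac{18M}\eps\le\frac{26M}{\eps}.
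\]
Since $\sigma\ge\phi$, we have $G=1$ wherever $\phi\ge3\Lambda=\eps T$. Division by $\tau$ completes the proof.
\end{proof}

\subsection{Weighted estimates}
Thin jets may reach great heights, so we need a vertical weight as well. Let
\[
Y=\eps^{-2}T,\qquad \chi(x,z)=\rho(x)e^{-z/Y}.
\]
Then $\chi\le\rho$, $Y/R\le\eps$ and
\begin{equation}\label{eq:gradchi}
|\nabla\chi|\le\frac{2\eps^2}{T}\chi .
\end{equation}

\begin{lemma}\label{lem:mass}
For $0\le t\le T$,
\begin{equation}\label{eq:mass}
\int\rho\le(1+\eps)M,\qquad \int\rho z\le(1+\eps)M-E_k,\qquad\int\chi|u|\le2M .
\end{equation}
Moreover,
\begin{equation}\label{eq:meanp}
\Big\langle\int\chi\,(p+z)\Big\rangle\le2M-2\langle E_k\rangle+O(\eps M).
\end{equation}
\end{lemma}

\begin{proof}
The function $m(t)=\int\rho$ satisfies $m'\le R^{-1}\sqrt{2Mm}$ and $m(0)=M$. Hence $m\le(1+\eps^3)^2M\le(1+\eps)M$. The second bound follows from \eqref{eq:potential} and \eqref{eq:normal}, and the third from the Cauchy--Schwarz inequality.

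Let $f=Y\rho\,(1-e^{-z/Y})$. This function vanishes on the bed, and
\[
f_z=\chi,\qquad 0\le f\le\rho\min(z,Y),\qquad |\nabla_xf|\le Y/R\le\eps .
\]
Taking $\xi=fe_z$ in \eqref{eq:transport}, we get
\[
\ddt\int fw=\int\big(\chi w^2+w\,\nabla_x\phi\cdot\nabla_xf+\chi p-f\big)\ge\int\chi p-\int\rho z-2\eps M .
\]
Since $\int f^2\le Y\int\rho z\le2YM$, we have $|\int fw|\le2M\sqrt Y\le2\eps MT$. Averaging in time gives $\langle\int\chi p\rangle\le\langle\int\rho z\rangle+6\eps M$. Now add $\langle\int\chi z\rangle\le\langle\int\rho z\rangle$ and use \eqref{eq:mass}.
\end{proof}

In particular, $\int_0^T\!\int\chi\,(p+z)\dd t\lesssim MT$, with a non-negative integrand.

\begin{lemma}\label{lem:momentum}
For $0\le t\le T$ one has $\int\chi\,\nabla_x\phi=P+O(\eps M)$.
\end{lemma}

\begin{proof}
Since $0\le\rho-\chi\le\rho\sqrt{z/Y}$, the Cauchy--Schwarz inequality and \eqref{eq:mass} bound the difference at $t=0$ by $2M/\sqrt Y\le2\eps M$. For a horizontal unit vector $e$, take $\xi=\chi e$ in \eqref{eq:transport}. By \eqref{eq:gradchi},
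\[
\Big|\ddt\int\chi\,u\cdot e\Big|\le\frac{2\eps^2}T\int\chi\,\big(|u|^2+p\big),
\]
and the integral of the right-hand side over $[0,T]$ is $O(\eps^2M)$.
\end{proof}

\subsection{The bulk of the fluid}
Define
\[
S(t)=\{(x,z)\in\Omega(t)\colon -T/\eps<\phi<\eps T\},\qquad E_S(t)=\frac12\int_{S(t)}\chi\,|u|^2 .
\]
We show that $S(t)$ contains almost all of the weighted volume, and that the virial inequality holds on it. Both facts come from the identity
\begin{equation}\label{eq:renorm}
\ddt\int\chi F(\phi)=\int\chi F'(\phi)\big(\tfrac12|u|^2-p-z\big)+\int F(\phi)\,u\cdot\nabla\chi,
\end{equation}
valid when $F$ is $C^1$ and $F$, $F'$ are bounded. By \eqref{eq:gradchi} and \eqref{eq:mass}, the last term is at most $4\eps^2MT^{-1}\sup|F|$ in absolute value.

\begin{lemma}\label{lem:bulk}
For $\eps T\le t\le T$ one has $\int_{\Omega(t)\setminus S(t)}\chi\lesssim\eps M$.
\end{lemma}

\begin{proof}
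The set $\{\phi\ge\eps T\}$ is covered by Proposition~\ref{prop:fall}. For the remaining part, choose $F$ with $F=1$ on $(-\infty,-T/\eps]$, $F=0$ on $[-\eps T,\infty)$ and $-2\eps/T\le F'\le0$. Then $F(\phi_0)=0$ by \eqref{eq:normal}, and \eqref{eq:renorm} gives
\[
\int\chi F(\phi)\le\frac{2\eps}T\int_0^T\!\!\int\chi\,(p+z)\dd t+4\eps^2M\lesssim\eps M .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:virial}
One has $3\langle E_S\rangle\le2M+O(\eps M)$.
\end{proposition}

\begin{proof}
Choose $F$ with $F(a)=a$ on $[-T/\eps,\eps T]$, $0\le F'\le1$ and $-2T/\eps\le F\le2\eps T$. By \eqref{eq:renorm} and $p+z\geq0$,
\[
E_S\le\ddt\int\chi F(\phi)+\int\chi\,(p+z)+8\eps M .
\]
The integral $\int\chi F(\phi)$ is at least $-\eps TM$ at $t=0$, and at most $4\eps TM$ at $t=T$. Averaging in time and using \eqref{eq:meanp}, we obtain
\[
\langle E_S\rangle\le2M-2\langle E_k\rangle+O(\eps M).
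\]
It remains to note that $E_S\le E_k$.
\end{proof}

\section{Breakdown in the water-wave equations}\label{sec:main}
We now return to physical units. Recall that $M$, $P$, $\cE$ and $U$ are defined in \eqref{eq:data}, and that $\omega$ is the oscillation of the initial potential.

\begin{theorem}\label{thm:main}
For every $\theta>0$ there is a constant $A$, depending only on $\theta$, with the following property. Consider periodic or localised data for the water-wave problem \eqref{eq:euler}, in two or three dimensions, such that
\[
3|P|^2\ge(4+\theta)M\cE .
\]
In the localised case, assume also that $R\ge A\,(U^2/g+\omega/U)$. Then the lifespan is finite, and
\[
T_*\le A\Big(\frac Ug+\frac\omega{U^2}\Big).
\]
In particular, every periodic classical solution that exists for all positive times satisfies $3|P|^2\le4ME$.
\end{theorem}

\begin{proof}
Normalise as in Section~\ref{sec:virial}, so that $\cE=M$. Let $\eps\le\frac1{10}$ and $A=\eps^{-15}$. Then \eqref{eq:standing} holds with $T=\eps^{-12}(1+\omega)$. Suppose that there is a classical solution on $[0,T]$.

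For $\eps T\le t\le T$, split the integral in Lemma~\ref{lem:momentum} over $S(t)$ and its complement. The Cauchy--Schwarz inequality, \eqref{eq:mass} and Lemma~\ref{lem:bulk} give
\[
|P|\le\sqrt{2(1+\eps)M\,E_S(t)}+O(\sqrt\eps\,M).
\]
Since $E_S\le M$, it follows that $|P|^2\le2ME_S(t)+O(\sqrt\eps\,M^2)$. On the remaining interval $[0,\eps T]$ we use $|P|^2\le2M^2$. Averaging over $[0,T]$ and applying Proposition~\ref{prop:virial}, we arrive at
\[
3|P|^2\le6M\langle E_S\rangle+O(\sqrt\eps\,M^2)\le(4+C\sqrt\eps)M^2,
\]
with an absolute constant $C$. If $\eps$ is chosen so that $C\sqrt\eps<\theta$, this contradicts the hypothesis. Hence $T_*\le T\le A(1+\omega)$, which is the stated bound in physical units.
\end{proof}

To apply the theorem, we prescribe a graph and the trace of the potential on it. Given smooth functions $H>0$ and $\psi$, and a number $L\ge1$, let
\begin{equation}\label{eq:longdata}
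\Omega(0)=\{0<z<H(x/L)\},\qquad \phi_0=L\psi(x/L)\quad\text{on }\Gamma(0).
\end{equation}
The slope of this surface is $O(1/L)$, with a constant depending on $H$. The potential $\phi_0$ minimises the Dirichlet integral among functions with the given trace. Truncation, and comparison with the extension that is independent of $z$, show that
\begin{equation}\label{eq:dirichlet}
\sup|\phi_0|\le L\sup|\psi|,\qquad E_k(0)\le\frac{L^d}2\int H|\nabla\psi|^2\dd y .
\end{equation}
Here and below, integrals in $y=x/L$ are taken over a period or over $\R^d$. The data in the next two corollaries launch classical solutions for a short time, by \cite{ABZ,La}.

\begin{corollary}\label{cor:periodic}
Let $H>0$ and $\psi$ be smooth functions on a flat torus, with
\begin{equation}\label{eq:shallow}
3\,\Big|\int H\nabla\psi\dd y\Big|^2>2\int H\dd y\int\big(H|\nabla\psi|^2+gH^2\big)\dd y .
\end{equation}
Then there is a constant $C$ such that the data \eqref{eq:longdata} have lifespan $T_*\le CL$ for every $L\ge1$.
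\end{corollary}

\begin{proof}
We have $M=L^d\int H\dd y$ and $E_p(0)=\frac g2L^d\int H^2\dd y$. The divergence theorem gives
\[
P=-L^d\int\psi\nabla H\dd y=L^d\int H\nabla\psi\dd y .
\]
By \eqref{eq:dirichlet} and \eqref{eq:shallow}, the hypothesis of Theorem~\ref{thm:main} holds with $\theta$ independent of $L$. Moreover, $U$ lies between two positive constants independent of $L$, and $\omega\le2L\sup|\psi|$.
\end{proof}

\begin{remark}
Let $d=1$, and let $\bar H$ and $H_*$ be the arithmetic and harmonic means of $H$. The choice $\psi'=c\,(1-H_*/H)$ has mean zero, and is the velocity that a long wave of permanent form and speed $c$ would have. It turns \eqref{eq:shallow} into
\[
c^2(\bar H-H_*)(\bar H-3H_*)>2g\bar H\,\overline{H^2},
\]
which holds for large $c$ as soon as $H_*<\bar H/3$. One may, for example, smooth a profile that takes two values in the ratio ten to one, each on half of the period.
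\end{remark}

\begin{corollary}\label{cor:hump}
Let $b,\psi\in C_c^\infty(\R^d)$, with $b\ge0$ and $\psi(y)=cy_1$ on the support of $b$. Assume that
\begin{equation}\label{eq:hump}
c^2\int b\dd y>2g\int b^2\dd y,
\end{equation}
as is the case when $b\neq0$ and $c^2>2g\max b$. Then there are $h_0>0$ and $C$ such that the data \eqref{eq:longdata} with $H=h+b$ have lifespan $T_*\le CL$, for all $0<h\le h_0$ and all $L\ge1$.
\end{corollary}

\begin{proof}
Take $R=rL$ and write $\beta=\int b\dd y$. Then
\[
L^{-d}M=\int\sech(|y|/r)\,(h+b)\dd y .
\]
By the divergence theorem and \eqref{eq:dirichlet}, the first component of $P$ is
\[
P_1=-L^d\int\sech(|y|/r)\,cy_1\,\partial_1b\dd y-\int_{\Omega(0)}\phi_0\,\partial_1\rho,\qquad\Big|\int_{\Omega(0)}\phi_0\,\partial_1\rho\Big|\le\frac{M\sup|\psi|}{r}.
\]
Also $E_p(0)=\frac g2L^d\int b^2\dd y$. Let first $h\to0$ and then $r\to\infty$. Uniformly in $L\ge1$, we obtain
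\[
L^{-d}M\to\beta,\qquad L^{-d}P_1\to c\beta,\qquad\limsup L^{-d}\cE\le\frac12\Big(c^2\beta+g\int b^2\dd y\Big).
\]
By \eqref{eq:hump}, there is thus a fixed $\theta>0$ such that $3|P|^2\ge(4+\theta)M\cE$ for all large $r$ and all $h\le h_0(r)$. In this range $U$ lies between two positive constants independent of $r$, $h$ and $L$, and $\omega\le2L\sup|\psi|$. The condition on $R$ in Theorem~\ref{thm:main} is therefore met once $r$ is fixed large enough, and the theorem gives $T_*\le CL$.
\end{proof}

\begin{remark}
Condition \eqref{eq:criterion} persists under every perturbation that changes $M$, $P$ and $E$ only slightly, however large its derivatives may be. The periodicity of the potential is essential, since it fixes the frame of reference. A fast uniform stream satisfies \eqref{eq:criterion}, but its potential is not periodic.
\end{remark}

\begin{remark}
The breakdown in Theorem~\ref{thm:main} is not merely a failure of the surface to be a graph, since overhanging solutions are included. Nor can the surface reach the bed while the velocity stays Lipschitz. Indeed, the vertical segment below a lowest point of $\Gamma(t)$ lies in the fluid, so $|w|\le z\|\nabla u\|_{L^\infty}$ at that point, and the distance to the bed decays at most exponentially. We expect the waves in Corollaries~\ref{cor:periodic} and~\ref{cor:hump} to overturn and end in a splash. To prove this, one would have to exclude an earlier loss of regularity, which we have not done.
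\end{remark}

\end{document}
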